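\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{hypothesis}[subsubsection]{Hypothesis}
\newtheorem{qAlph}{Question}
\renewcommand{\theqAlph}{\Alph{qAlph}}
\newtheorem{thmAlph}[qAlph]{Theorem}
\newtheorem{corAlph}[qAlph]{Corollary}

\newcommand{\GZip}{\mathop{\text{$G$-{\tt Zip}}}\nolimits}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Lscr}{\mathscr L}
\newcommand{\Nscr}{\mathscr N}
\newcommand{\Vscr}{\mathscr V}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\ufr}{\mathfrak u}
\newcommand{\pf}{\mathrm{pf}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}

\title[The cone conjecture in every degree]{The cone conjecture for automorphic vector bundles in every cohomological degree}
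\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cone conjecture of Goldring and Koskivirta predicts that the weights of mod $p$ automorphic forms are determined, up to multiples, by the stack of $G$-zips. We prove an extension of this prediction to coherent cohomology of every degree and to every stratum closure, with $G$-zips replaced by local shtukas. It holds at all primes of good reduction for compact Shimura varieties of Hodge type and for toroidal compactifications of PEL varieties of types A and C. The original conjecture for these varieties follows from the case of degree zero. An example shows that $G$-zips no longer suffice in degree two.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be the special fiber of a Hodge-type Shimura variety with hyperspecial level at $p$. De Rham cohomology defines a period map from $X$ to the stack of $G$-zips \cite{PWZ,Zh}. Goldring and Koskivirta \cite{GK} asked how much of the global geometry of $X$ can be recovered from this map. We study the form that their question takes for coherent cohomology.

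\begin{qAlph}\label{qA}
Given $q\geq0$, does a stack attached to the local group at $p$ determine the weights in which automorphic bundles on $X$, or on its strata, have nonzero cohomology in some degree $\leq q$?
\end{qAlph}

\subsection*{The cone conjecture}
Let $Y\to X$ be the flag space. It carries line bundles $\Lscr(\lambda)$, indexed by the characters $\lambda$ of a maximal torus $T$. For $\lambda$ dominant for the Hodge Levi subgroup, $\Lscr(\lambda)$ has the same cohomology as the automorphic vector bundle of weight $\lambda$ on $X$. Let $C_X$ be the set of $\lambda$ such that a positive power of $\Lscr(\lambda)$ has a nonzero section. Define $C_{\rm zip}$ in the same way on the stack of zip flags. The cone conjecture \cite[Conj.~2.1.6]{GK} asserts that $C_X=C_{\rm zip}$.

It was proved in \cite{GK} for Borel-type data of type $A_1^n$ and for types $C_2$ and split $A_2$. Diamond--Kassaei \cite{DK} independently treated Hilbert modular varieties. Further groups of small rank appear in \cite{GK2}. Koskivirta proved the conjecture for all varieties of $A_1$-type, with vanishing results on their strata \cite{Ko1}, and for Siegel varieties \cite{Ko2}. All of this concerns $H^0$. In higher degree there are sufficient conditions for vanishing, derived from theorems of Kodaira type when $p$ is large \cite{LS,Al,Ya}, and Yang \cite{Ya} has given an ampleness criterion for unitary groups.

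\subsection*{Higher cohomology}
The literal extension of the conjecture to higher degree is false. On a compact quaternionic threefold, an anti-ample weight can support a class in $H^2$ of the stack of $G$-zips that survives all powers of Frobenius (Proposition~\ref{prop-counter}). The statement becomes true once de Rham cohomology is replaced by crystalline cohomology. So let $\Ycal$ be the stack of local shtukas with a flag refining the Hodge filtration. It is the quotient of a positive loop group by an Iwahori subgroup, and it receives a map from the perfection $Y^{\pf}$.

For a reduced closed substack $\Ycal'\subset\Ycal$, let $\Sigma^q(\Ycal')$ be the closure in $X^*(T)_{\mathbf R}$ of
\[
\{\lambda\in X^*(T)[1/p]\mid H^i(\Ycal',\Lscr(\lambda))\neq0\text{ for some }i\leq q\}.
\]
This set is defined by group theory at $p$ alone. For the preimage $Y'\subset Y$, define $\Sigma^q(Y')$ in the same way, using
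\[
H^i(Y'^{\,\pf},\Lscr(\lambda))=\varinjlim_n H^i(Y',\Lscr(p^n\lambda)).
\]
The limit along Frobenius plays the role of the multiples in the definition of $C_X$.

\begin{thmAlph}[Theorem~\ref{th-main}]\label{thB}
Let $p$ be any prime. Let $X$ be the special fiber, at a neat level hyperspecial at $p$, of either
\begin{enumerate}[(a)]
\item a compact Shimura variety of Hodge type, or
\item a smooth projective toroidal compactification of a PEL Shimura variety of type A or C.
\end{enumerate}
Then $\Sigma^q(Y')=\Sigma^q(\Ycal')$ for every $q\geq0$ and every $\Ycal'$.
\end{thmAlph}

For example, $Y'$ can be $Y$ itself, the closure of a flag stratum, or the preimage of the closure of a Newton stratum or a central leaf in the stack. The case $q=0$ already gives a uniform answer to the question on strata in \cite[\S2.1]{GK}, once the stack is enlarged and cones are replaced by their closures. Put $\Sigma^q=\Sigma^q(\Ycal)$ and $\Sigma^{-1}=\emptyset$.

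\begin{corAlph}\label{corC}
Let $X$ be as in Theorem~\ref{thB}.
\begin{enumerate}[(a)]
\item The cone conjecture holds: $C_X=C_{\rm zip}$.
\end{enumerate}
In the compact case, moreover:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item If a compact set $\Omega$ is disjoint from $\Sigma^q$, then for all large $n$ one has $H^i(Y,\Lscr(\lambda))=0$ for $i\leq q$ and $\lambda\in p^n\Omega\cap X^*(T)$.
\item For a dense set of $\lambda\in\Sigma^q\setminus\Sigma^{q-1}$, the group $H^q(Y^\pf,\Lscr(\lambda))$ contains a class that is nonzero throughout the prime-to-$p$ tower and is fixed by the prime-to-$p$ Hecke action.
\item $\Lscr(\lambda)$ is ample on $Y$ if and only if $-\lambda\notin\Sigma^{\dim Y-1}$.
\end{enumerate}
\end{corAlph}

Thus the effective cone and the ample cone are described by the two extreme cases of one theorem. The classes in (c) are analogues of Hasse invariants in higher degree.

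\subsection*{The method}
The proof uses neither induction on strata nor Hecke operators. Consider two shtukas over a valuation ring, and an isomorphism between them modulo $p^m$ over the fraction field. The Frobenius equation forces the poles of the Teichm\"uller coefficients of this isomorphism to grow geometrically. Estimates of this kind are familiar from the theory of slope filtrations \cite{Ke}. We show that the dominant term lies in a fixed representation $\ufr$, whose dimension is exactly $\dim X$.

This gives a Noether normalization of $X$ over the stack of $m$-truncated shtukas. It is equivariant to leading order, and any given function has degree tending to zero as $m\to\infty$. As a result, the direct image of $\Ocal_X$ on the stack is built from line bundles of arbitrarily small weight, placed in nonnegative degrees. Both inclusions in Theorem~\ref{thB} follow from this. The use of Frobenius to absorb bounded twists goes back to work on partial positivity \cite{Ar,To}.

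\subsection*{Outline}
\S\ref{sec-review} recalls shtukas and flag spaces. \S\ref{sec-statement} states the general theorem and checks its hypotheses for Shimura varieties. The Noether normalization is constructed in \S\ref{sec-normal}, and the theorem is proved in \S\ref{sec-proof}. Corollary~\ref{corC} and the counter-example are in \S\ref{sec-conseq}.

\section{Review of shtukas, flag spaces and automorphic bundles}\label{sec-review}

\subsection{Notation}
Put $k=\overline{\mathbf F}_p$ and let $\sigma$ be the Witt vector Frobenius. Let $\Gcal$ be a connected reductive group over $\mathbf Z_p$ with special fiber $G$. Let $\mu$ be a minuscule cocharacter of $\Gcal_{W(k)}$. It grades the Lie algebra as $\gfr=\gfr_-\oplus\gfr_0\oplus\gfr_+$, with weights $-1,0,1$.

Let $P\subset G_k$ be the parabolic subgroup with nonnegative weights, and $L$ the centralizer of $\mu$. Put $\ufr=\gfr_+\otimes k$ and $d=\dim\ufr$. We assume $d\geq1$. Fix a Borel pair $T\subset B\subset P$ with $T\subset L$. Put $\Lambda=X^*(T)[1/p]$ and fix a norm on $\Lambda_{\mathbf R}$.

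\subsection{Shtukas and their truncations (\cite{BP,XZ})}
Let $K_m$ be the smooth affine $k$-group $R\mapsto\Gcal(W_m(R))$, and put $K=\varprojlim K_m^\pf$. Let $K_\mu$ and $I$ be the preimages of $P$ and $B$ in $K$. For $g\in K_\mu$, the element
\[
g'=\mu(p)\,g\,\mu(p)^{-1}
\]
lies in $K$. Let $K_\mu$ act on $K$ by $u\cdot g=g^{-1}u\,\sigma(g')$, and define stacks on perfect $k$-schemes by
\[
\Xcal=[K/K_\mu],\qquad \Ycal=[K/I].
\]
The stack $\Xcal$ classifies local shtukas, or $(\Gcal,\mu)$-displays. The point $u$ corresponds to the crystal with Frobenius $u\,\sigma(\mu(p))\,\sigma$.

Let $E_m\subset K_m\times K_m$ be the smooth subgroup whose perfection is the image of $g\mapsto(g,\sigma(g'))$. The kernel of this map consists of the $g\equiv1\bmod p^m$ whose $\gfr_-$-component vanishes modulo $p^{m+1}$. Hence $\dim E_m=\dim K_m$. The projection $E_m\to P$ has connected unipotent kernel, and Teichm\"uller lifts on the big cell show that it is smooth. So the preimage $H_m$ of $B$ is smooth, connected and solvable, with character group $X^*(T)$.

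For $m=1$, the group $E_1$ is the zip group. Thus $[K_1/E_1]=\GZip$, and $[K_1/H_1]$ is the stack of zip flags.

\subsection{Flag spaces and cohomology}
Put $A=\Ocal(K)$ and $A_m=\Ocal(K_m)$. A quasi-coherent sheaf on $\Ycal$ is an $A$-module $M$ with a compatible rational action of $I$. Its cohomology is the Hochschild cohomology $H^i(I,M)$. This extends to complexes, and commutes with filtered colimits of complexes whose cohomology is uniformly bounded below. Each $\lambda\in\Lambda$ is a character of $I$ and defines a line bundle $\Lscr(\lambda)$. We write $M(\lambda)=M\otimes\Lscr(\lambda)$.

A \emph{shtuka} on a $k$-scheme $X$ is a morphism $\zeta:X^\pf\to\Xcal$. Equivalently, it is a $K_\mu$-torsor $\tilde X\to X^\pf$ with an equivariant map $u:\tilde X\to K$. We always suppose that the induced $P$-torsor is pulled back from a given $P$-torsor on $X$, the \emph{Hodge torsor}. The bundles associated with representations of $L$ are called \emph{automorphic}. The \emph{flag space} $Y$ is the quotient of the Hodge torsor by $B$. So $Y^\pf=\tilde X/I$, and we also write $\zeta$ for the map $Y^\pf\to\Ycal$.

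Write $\zeta_m:X^\pf\to[K_m/E_m]$ for the truncation and $\tilde X_m$ for the corresponding $E_m^\pf$-torsor. Then $\tilde X=\varprojlim\tilde X_m$.

\section{The theorem}\label{sec-statement}

\subsection{Sets of weights}
In what follows, $M$ is a complex of quasi-coherent sheaves on $\Ycal$ with cohomology in degrees $\geq0$, and $\zeta^*M$ is its derived pullback.

\begin{definition}
Let $\Sigma^q(M)\subset\Lambda_{\mathbf R}$ be the closure of the set of $\lambda\in\Lambda$ such that $H^i(\Ycal,M(\lambda))\neq0$ for some $i\leq q$. Define $\Sigma^q(\zeta^*M)$ in the same way, using cohomology on $Y^\pf$.
\end{definition}

\begin{hypothesis}\label{hyp}
The scheme $X$ is nonempty, smooth and projective of pure dimension $d$, and carries a shtuka $\zeta$. There is a birational morphism $\pi:X\to X^*$ to a projective scheme such that:
\begin{enumerate}[(a)]
\item For some character $\chi$ of $L$, the line bundle $\Lscr(\chi)$ on $X$ is the pullback of an ample line bundle on $X^*$.
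\item Two $k$-points in the same fiber of $\pi$ have isomorphic shtukas.
\item $R^i\pi_*(\Omega^d_X\otimes\Vscr)=0$ for all $i>0$ and all automorphic bundles $\Vscr$.
\end{enumerate}
\end{hypothesis}

If some automorphic line bundle is ample, one takes $\pi=\mathrm{id}$, and (b), (c) are empty. We make no assumption of smoothness or surjectivity on $\zeta$.

\begin{theorem}\label{th-main}
Assume Hypothesis~\ref{hyp}. For all $M$ and all $q\geq0$:
\begin{enumerate}[(a)]
\item $\Sigma^q(\zeta^*M)=\Sigma^q(M)$.
\item If $\lambda\in\Lambda\setminus\Sigma^{q-1}(M)$, then $H^q(\Ycal,M(\lambda))\to H^q(Y^\pf,\zeta^*M(\lambda))$ is injective.
\end{enumerate}
\end{theorem}

Perfect rings are Tor-independent over a perfect base \cite[Lemma~3.16]{BS}. So $\zeta^*\Ocal_{\Ycal'}$ is the structure sheaf of $Y'^{\,\pf}$, and the conclusion of Theorem~\ref{thB} is the case $M=\Ocal_{\Ycal'}$.

\subsection{Shimura varieties}
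Let $X$ be as in Theorem~\ref{thB}(a). It is smooth \cite{Ki,KM} and projective of dimension $d$, and its Hodge line bundle is ample \cite{MP}. The crystalline cohomology of the universal abelian scheme, with its tensors, defines a shtuka \cite[\S7.2]{XZ}, \cite[\S4]{PR}. Its Hodge torsor is the usual one, and it is compatible with the prime-to-$p$ Hecke action. So Hypothesis~\ref{hyp} holds with $\pi=\mathrm{id}$.

In case (b), let $X^*$ be the minimal compactification \cite{La1}. The Dieudonn\'e crystal extends to a logarithmic crystal on $X$, whose value on $X$ is the canonical extension of de Rham cohomology \cite[\S1.3]{MP}. Evaluating it on the Witt vectors of $X^\pf$, with the Teichm\"uller logarithmic structure, gives the shtuka. (See \cite{MW} for a general theory of such extensions.) The automorphic bundles are then the canonical extensions.

Condition (a) holds for the Hodge line bundle. Over $k$, the \'etale and multiplicative parts of a Dieudonn\'e module split off. So the shtuka at a boundary point depends only on the cusp and on the abelian part of the semi-abelian fiber, which gives (b). By the logarithmic Kodaira--Spencer isomorphism, $\Omega^d_X\otimes\Vscr$ is a subcanonical extension. Hence (c) is Lan's theorem that subcanonical extensions of automorphic bundles have no higher direct images on the minimal compactification \cite[Th.~3.9]{La2}.

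\section{A Noether normalization}\label{sec-normal}

From now until the end of \S\ref{sec-proof} we assume Hypothesis~\ref{hyp}. We may and do take $X$ connected.

\subsection{A growth estimate}
Let $F$ be an algebraically closed extension of $k$ with a non-archimedean absolute value and valuation ring $O$. For $a=\sum[a_i]p^i\in W(F)$, put $|a|_j=\max_{i<j}|a_i|$. For $c\in F$, one has $|a|_j\leq|c|$ if and only if $a\in[c]W(O)+p^jW(F)$. Hence $|\cdot|_j$ is ultrametric and submultiplicative. Also $|\sigma a|_j=|a|_j^p$ and $|pa|_{j+1}=|a|_j$.

Fix a closed embedding $\Gcal\subset SL_N$. The norm of a matrix is the maximum over its coordinates in any $W(k)$-basis of the matrix algebra. The Teichm\"uller coefficients $g_i$ of a matrix $g$ are taken entry by entry. For $g\in K(F)$ we have $|g|_j\geq1$ and $|g^{-1}|_j\leq|g|_j^N$, and $|g|_j$ is unchanged by multiplication by $K(O)$ on either side. Fix $\ell\geq1$ such that $p^\ell\Ad\mu(p)^{\pm1}$ preserve the integral matrices.

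We write $o(1)$ for a quantity that tends to $0$ as $m\to\infty$, uniformly in $F$ and in the points considered.

\begin{lemma}\label{lem-growth}
Let $g\in K_\mu(F)$. Suppose that $u_1\cdot g=u_2$ in $K_m(F)$ for some $u_1,u_2\in K_m(O)$. Put $s=|g|_m$.
\begin{enumerate}[(a)]
\item For $j\leq m$, one has $|g'|_j^p=|g|_j$ and $\log|g|_j\leq p^{-\lfloor(m-j)/\ell\rfloor}\log s$.
\item If $m$ is large, in terms of $\Gcal\subset SL_N$ and $\mu$ only, there is $\xi\in\ufr(F)$ with
\[
|g-p^{m-1}g_0\xi|_m\leq s^{3/5}.
\]
\end{enumerate}
\end{lemma}

In (b) we identify $p^{m-1}W_m(F)$ with $F$.

\begin{proof}
We have $\sigma(g')\equiv u_1^{-1}gu_2\bmod p^m$, which gives the equality in (a). For $j+\ell\leq m$, it follows that $|g|_j^p\leq|g'|_{j+\ell}^p=|g|_{j+\ell}$. Iteration proves (a).

For (b), put $r=\lceil2m/3\rceil$ and suppose $2r\geq m+\ell$. By (a), $|g|_r=s^{o(1)}$. Since $\Gcal$ is smooth, its first infinitesimal neighborhood in the space of matrices retracts onto it. The retraction is given by fixed polynomials over $\mathbf Z_p$. Apply them to $\sum_{i<r}[g_i]p^i$ modulo $p^{2r}$, and lift the result to $\gamma\in K(F)$. Then
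\[
\gamma\equiv g\bmod p^r,\qquad |\gamma|_{2r}=s^{o(1)}.
\]
In particular $\gamma\in K_\mu(F)$ and $|\gamma'^{-1}|_m=s^{o(1)}$.

Write $\gamma^{-1}g\equiv1+\eta_-+\eta_0+\eta_+\bmod p^{2r}$, with $\eta_*\in p^r\gfr_*\otimes W(F)$. Conjugation by $\mu(p)$ gives
\[
\gamma'^{-1}g'\equiv1+p^{-1}\eta_-+\eta_0+p\eta_+\pmod{p^m}.
\]
By (a), the left side has norm at most $s^{1/p+o(1)}$. Use a basis of the matrix algebra that contains bases of $\gfr_-$, $\gfr_0$ and $\gfr_+$. We find that $|\eta_-|_m$, $|\eta_0|_m$ and $|\eta_+|_{m-1}$ are at most $s^{1/p+o(1)}$. Let $\xi\in\ufr(F)$ have as coordinates the Teichm\"uller coefficients of index $m-1$ of the coordinates of $\eta_+$. Then $|\gamma^{-1}g-p^{m-1}\xi|_m\leq s^{1/p+o(1)}$. Multiply by $\gamma$ and use $1/p<3/5$.
\end{proof}

We call any $\xi$ as in (b) a \emph{leading term} of $g$. Since $|g_0^{\pm1}|=s^{o(1)}$, it satisfies
\begin{equation}\label{eq-size}
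\max(1,|\xi|)=s^{1+o(1)}.
\end{equation}
For $h\in K_\mu(k)$, the element $\Ad(h_0)^{-1}\xi$ is a leading term of $gh$.

\subsection{Test points}
Let $S$ be a proper $k$-scheme with a map $S^\pf\to[K_m/E_m]$, and let $\tilde S_m$ be the associated perfect torsor. A \emph{test point} of level $m$ is a point $z\in\tilde S_m(F)$, for some $F$ as above, with $u(z)\in K_m(O)$. Its image in $S(F)$ extends to an $O$-point. We call the image of the closed point the \emph{center} of $z$.

The torsor is trivial over $O$. So $z=z^\circ g$ with $z^\circ\in\tilde S_m(O)$ and $g\in K_\mu(F)$, and Lemma~\ref{lem-growth} applies to $g$. We keep the notation $z^\circ$, $g$, $s$ below. If $s=1$, then $g$ and $g'$ are integral modulo $p^m$, so $z\in\tilde S_m(O)$.

Let $f$ be a function on the part of $\tilde S_j$ above an open set $U\subset S$. The coaction gives a finite expression $f(zg)=\sum f_i(z)\phi_i(g)$, where the $\phi_i$ are functions on $E_j^\pf$. By Lemma~\ref{lem-growth}(a), if $f$ and $j$ are fixed, then
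\begin{equation}\label{eq-fixed}
|f(z)|\leq s^{o(1)}
\end{equation}
for test points of level $m$ centered in $U$. The same holds for test points of level $m$ on proper schemes over $S$ whose level $j$ truncation is pulled back from $S$.

\subsection{Contracting the boundary}
The next lemma is needed only when $\pi\neq\mathrm{id}$. When $\pi=\mathrm{id}$, take $X^{(m)}=S^{(m)}=X$.

\begin{lemma}\label{lem-cover}
There is a tower of finite Galois extensions of $k(X)$, with normalizations $X^{(m)}\to X$, such that the pullback of $\zeta_m$ to $X^{(m),\pf}$ factors through $S^{(m),\pf}$. Here $X^{(m)}\to S^{(m)}\to X^*$ is the Stein factorization.
\end{lemma}

\begin{proof}
By Hypothesis~\ref{hyp}(b) and Chevalley's theorem, every $\zeta_n$ is pointwise constant on every geometric fiber $X_\eta$ of $\pi$. Fix a point $x$ of $X_\eta$. The reduced scheme $X_\eta^\pf$ maps to the orbit of $\zeta_n(x)$. So over $X_\eta^\pf$ the torsor $\tilde X_m$ reduces to the image of $\Aut(\zeta_n(x))$ in $E_m$.

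These images stabilize as $n$ grows, and the points of the stable image lift to $\Aut(\zeta(x))$. The endomorphisms of a crystal over an algebraically closed field form a finitely generated $\mathbf Z_p$-module, so the stable image is finite. Thus $\tilde X_m$ becomes trivial on a finite \'etale cover of $X_\eta^\pf$.

By proper base change, this cover extends to a finite \'etale cover $V'\to X\times_{X^*}V$, for an \'etale neighborhood $V$ of $\eta$. The trivialization spreads to the perfect geometric fibers over a dense open subset of the closure of $\eta$. By noetherian induction, finitely many such $V'$ suffice for all fibers of $\pi$. Choose a Galois extension of $k(X)$ that contains the function fields of their components and the extension chosen for $m-1$. By normality, the covers split over $X^{(m)}\times_{X^*}V$. So $\tilde X_m$ is trivial on the geometric fibers of $X^{(m),\pf}\to S^{(m),\pf}$.

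For the perfection of a proper surjection with connected geometric fibers, pullback is an equivalence onto the vector bundles that are trivial on geometric fibers \cite[Prop.~6.1, Th.~6.13]{BS}. Exactness can be tested on points, so the torsor descends by Tannaka duality. The map $u$ descends because $K_m$ is affine.
\end{proof}

\subsection{The normalization}

\begin{theorem}\label{th-normal}
For every large $m$ there are a morphism $y:\tilde X_m\to\ufr$ and a number $\theta<1$ with the following properties. Put $t(z)=\max(1,|y(z)|)$.
\begin{enumerate}[(a)]
\item The map $(u,y):\tilde X_m\to(K_m\times\ufr)^\pf$ is the perfection of a proper, generically finite surjection.
\item For every test point $z$ and every $h\in E_m(k)$,
\[
|y(zh)-\Ad(h_0)^{-1}y(z)|\leq t(z)^\theta.
\]
\item Let $f$ be a function on $\tilde X$ above an open set $U\subset X$, and let $\delta>0$. If $m$ is large enough, then $|f(z)|\leq t(z)^\delta$ for all test points of level $m$ centered in $U$.
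\end{enumerate}
\end{theorem}

\begin{proof}
Write $\tilde S_m$ for the level $m$ torsor over $S^{(m),\pf}$. The bundle $\Lscr(\chi)$ is ample on $S^{(m)}$.

\medskip\noindent\textbf{1) A matrix of global sections.}
Let $\Vscr$ be the bundle on $S^{(1),\pf}$ associated with row vectors of length $N$. Resolve it, to length $d$, by sums of powers of $\Lscr(\chi)$. Choose $n>0$ so that $\Vscr\otimes\Lscr(n\chi)$ is globally generated and all powers in the twisted resolution are positive. The resolution stays exact on every $S^{(m),\pf}$. There, ample line bundles have no higher cohomology, by Serre vanishing. Replacing $\chi$ by $n\chi$, we get
\[
H^1(S^{(m),\pf},\Vscr\otimes\Lscr(\chi))=0\quad\text{for all }m.
\]
Fix finitely many generating sections. They form the rows of a matrix $v_0$ of functions on $\tilde S_1$, of rank $N$ everywhere. The obstructions to lifting a section from $W_j$ to $W_{j+1}$ lie in the group above. So for each $m$, the matrix $v_0$ lifts to a matrix $v$ of $W_m$-valued functions on $\tilde S_m$ with
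\begin{equation}\label{eq-v}
v(zg)=[\chi(g_0)]^{-1}\,v(z)\,g.
\end{equation}

\medskip\noindent\textbf{2) A left inverse.}
For a test point, $v(z^\circ)$ is split injective over $W_m(O)$. Hence $|v(z)|_m=|\chi(g_0)|^{-1}s=s^{1+o(1)}$. For large $m$, integrality of $v(z)$ therefore forces $s=1$. By the valuative criterion, $(u,v)$ is the perfection of a proper map to an affine scheme.

On the other hand, $\tilde S_m$ is quasi-affine, because it is affine over $S^{(m)}$ and trivializes an ample line bundle. So $\tilde S_m$ is affine. Fix one such level $m_1$, and a matrix $w$ of functions on $\tilde S_{m_1}$ with $wv_0=1$.

\medskip\noindent\textbf{3) The leading term.}
For $m\geq m_1$, let $y':\tilde S_m\to\ufr$ be the image of $w\,v_{m-1}$ under a fixed linear projection of the matrix algebra onto $\ufr$. Let $z=z^\circ g$ be a test point and $\xi$ a leading term of $g$. Put $\tau=\max(1,|\xi|)$. By \eqref{eq-v},
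\[
|v(z)-p^{m-1}v_0(z)\xi|_m\leq s^{3/5+o(1)}.
\]
The same bound then holds for $|v_{m-1}(z)-v_0(z)\xi|$. Since $w$ is independent of $m$, \eqref{eq-fixed} gives $|w(z)|\leq s^{o(1)}$. By \eqref{eq-size}, for large $m$ we obtain $|y'(z)-\xi|\leq\tau^{3/4}$.

\medskip\noindent\textbf{4) Descent to $X$.}
Let $\Gamma$ be the Galois group of $X^{(m)}/X$, and let $n$ now be the largest power of $p$ dividing $|\Gamma|$. Pull $y'$ back to the torsor over $X^{(m)}$. For each coordinate, take the $n$-th elementary symmetric function of its $\Gamma$-conjugates. Divide it by $\binom{|\Gamma|}{n}$, which is prime to $p$, and extract the $n$-th root. This defines $y$ on $\tilde X_m$.

All lifts to $X^{(m)}$ of a test point of $X$ can be written with the same $g$. So each coordinate satisfies $|y_i(z)^n-\xi_i^n|\leq\tau^{n-1/4}$. Hence
\[
|y(z)-\xi|\leq\tau^\theta,\qquad\theta=1-\frac1{4n}.
\]
In particular $t(z)=\tau=s^{1+o(1)}$. Now (b) follows by applying this estimate to $z$ and to $zh$, and (c) follows from \eqref{eq-fixed}.

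If $t(z)=1$, then $s=1$. So the valuative criterion gives the properness in (a). A connected component of a fiber of $(u,y)$ is proper and trivializes $\Lscr(\chi)$, so it lies over a single point of $X^*$. Where $\pi$ is an isomorphism, it is then contained in an affine scheme, and is a point. So the map is generically finite. It is surjective because source and target are irreducible of dimension $d+\dim K_m$.
\end{proof}

\section{Proof of Theorem~\ref{th-main}}\label{sec-proof}

\subsection{Models of finite type}
Let $m$ be large. For $e$ large, $\zeta_m$ factors through $X^{1/p^e}$, compatibly with the Hodge torsor. We get an $E_m$-torsor $Z_m\to X^{1/p^e}$ with perfection $\tilde X_m$, and an equivariant map $u:Z_m\to K_m$. Choose a power $\kappa$ of $p$, depending on $m$, such that the functions $y_i^\kappa$ are regular on $Z_m$. Then
\[
\nu=(u,y_1^\kappa,\dots,y_d^\kappa):Z_m\longrightarrow K_m\times\mathbf A^d
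\]
is a proper surjection between smooth varieties of the same dimension.

Fix a finite affine open cover of $X$. Let $C$ and $C_m$ be the \v Cech complexes of the structure sheaves of $\tilde X$ and $Z_m$ for the induced affine covers. The pair $(A,C)$ is the filtered union of the pairs $(A_m^{1/p^n},C_m^{1/p^n})$.

All tensor products of complexes below are derived. They can be computed by the bar construction, which is equivariant and commutes with filtered colimits. By descent along $\tilde X\to Y^\pf$,
\begin{equation}\label{eq-proj}
H^i(Y^\pf,\zeta^*M(\lambda))=H^i\bigl(I,(M\otimes_AC)(\lambda)\bigr).
\end{equation}

\begin{lemma}\label{lem-tor}
One has $H^i(Z_m,\omega_{Z_m})=0$ for $i>0$. The complex $C_m$ and the cone of $A_m\to C_m$ have Tor-amplitude in degrees $\geq0$ over $A_m$.
\end{lemma}

\begin{proof}
The direct image of $\Ocal_{Z_m}$ on $X^{1/p^e}$ is a union of iterated extensions of automorphic bundles. Frobenius pullbacks of automorphic bundles are automorphic. So by Hypothesis~\ref{hyp}(c), $\omega_{Z_m}$ has no higher cohomology above any affine open subset of $X^*$.

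Choose sections of a power of the ample bundle on $X^*$ with no common zero. They define functions on $Z_m$, and $H^i(Z_m,\omega_{Z_m})$ vanishes for $i>0$ after inverting any one of them. These functions generate the unit ideal, since $Z_m\to\operatorname{Spec}\Ocal(Z_m)$ is surjective by the properness of $\nu$. This proves the first claim.

By duality, $R\nu_*\Ocal$ is the derived dual of a coherent sheaf on the smooth scheme $K_m\times\mathbf A^d$. So it has Tor-amplitude in degrees $\geq0$. The fibers of $\nu$ are nonempty, so $\Ocal\to R\nu_*\Ocal$ is injective on $H^0$ after tensoring with any residue field. Its cone therefore has the same property. Finally, $\Ocal(K_m\times\mathbf A^d)/A_m$ is free over $A_m$.
\end{proof}

\subsection{Small complexes}
Fix $q$. Let $c$ bound the norms of the weights of $\ufr$. For an integer $a\geq0$, let $C_{m,\leq a}\subset C_m$ be the subcomplex whose sections over $U$ are the functions with
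\begin{equation}\label{eq-degree}
|f(z)|\leq t(z)^{\kappa a}\quad\text{for all test points centered in }U.
\end{equation}
Theorem~\ref{th-normal}(b) gives $t(zh)=t(z)$. So $C_{m,\leq a}$ is a complex of $H_m$-equivariant $A_m$-modules. We work in the derived category of such modules.

\begin{definition}
An object is \emph{$r$-small} if it is a finite iterated extension of perfect objects represented by complexes
\[
A_m\otimes V^0\to A_m\otimes V^1\to\cdots
\]
starting in degree $0$. Here the $V^j$ are finite-dimensional representations of $H_m$, and the weights of $V^0,\dots,V^q$ have norm at most $r$.
\end{definition}

\begin{proposition}\label{prop-small}
There is a constant $c_m$ such that, for every $a$, the inclusion $C_{m,\leq a}\to C_m$ factors through a $(c\kappa a+c_m)$-small object.
\end{proposition}

\begin{proof}
Let $\overline Z$ and $Z^*$ be the normalizations in $Z_m$ of $X^{1/p^e}\times K_m\times\mathbf P^d$ and of $K_m\times\mathbf P^d$. Let $\rho:\overline Z\to Z^*$ be the natural map. Write $\partial$ for the pullback of the hyperplane at infinity to either scheme, and $\Ocal(1)=\Ocal(\partial)$. The map $Z_m\to X^{1/p^e}\times K_m\times\mathbf A^d$ is proper and affine, so $Z_m=\overline Z\setminus\partial$.

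By normality, \eqref{eq-degree} describes the sections of $\Ocal(a)$ on $\overline Z$ above $U$. These spaces are stable under $H_m$. Taking Proj of their direct sum, we see that $H_m$ acts on $\overline Z$ and $Z^*$, compatibly with $\rho$ and $\partial$. By Theorem~\ref{th-normal}(b), the sections $y_i^\kappa$ of $\Ocal(1)$ transform linearly on the reduced boundary of $Z^*$. They define an equivariant finite map
\[
\psi:\partial_{\rm red}\longrightarrow K_m\times\mathbf P^{d-1},
\]
where the homogeneous coordinates span a representation with weights of norm at most $c\kappa$.

We use equivariant Grothendieck duality \cite{Ha}. Let $D$ and $D^*$ be the dualizing complexes of $\overline Z$ and $Z^*$ relative to $K_m$, shifted by $[-d]$. They lie in degrees $\geq0$. The sheaf $\Nscr=\rho_*\mathscr H^0(D)$ is torsion-free. By Lemma~\ref{lem-tor}, the map $\Nscr\to R\rho_*D$ is an isomorphism away from $\partial$. The same holds for its dual
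\[
R\rho_*\Ocal\longrightarrow R\mathscr Hom(\Nscr,D^*).
\]
Hence the composite $C_{m,\leq a}\to R\Gamma(\overline Z,\Ocal(a))\to R\Gamma(Z_m,\Ocal)=C_m$ factors through
\[
J_a=R\mathrm{Hom}(\Nscr(-a),D^*)=\bigl(R\Gamma(Z^*,\Nscr(-a))[d]\bigr)^\vee.
\]
Here $\vee$ is the derived dual over $A_m$. It remains to show that $J_a$ is small.

The fibers of $Z^*\to K_m$ have dimension $d$. So $R\Gamma(Z^*,\Nscr)[d]$ lies in degrees $\leq0$, and has a resolution by modules $A_m\otimes V$ in those degrees. Thus $J_0$ is $r$-small for some $r$. The cone of $J_a\to J_{a+1}$ is
\[
\bigl(R\Gamma(\partial,\Nscr|_\partial(-a))[d-1]\bigr)^\vee.
\]
The sheaf $\Nscr|_\partial$ is a finite iterated extension of equivariant sheaves on $\partial_{\rm red}$. Push each of them forward by $\psi$, and choose a resolution
\[
\cdots\to V_1\otimes\Ocal(-n_1)\to V_0\otimes\Ocal(-n_0),\qquad n_j\geq d.
\]
These choices do not depend on $a$. On $\mathbf P^{d-1}$, the sheaf $\Ocal(-n_j-a)$ has cohomology only in degree $d-1$, with weights of norm at most $c\kappa(n_j+a)$. So the cone is $(c\kappa a+c_m)$-small for a suitable $c_m\geq r$. Induction on $a$ finishes the proof.
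\end{proof}

\subsection{From the stack to the variety}

\begin{proposition}\label{prop-key}
The complex $M\otimes_AC$ has cohomology in degrees $\geq0$, and $\Sigma^q(M\otimes_AC)\subset\Sigma^q(M)$.
\end{proposition}

\begin{proof}
The complex $M\otimes_AC$ is the filtered colimit of the tensor products of $M$ with $C_j^{1/p^n}$ over $A_j^{1/p^n}$. These lie in degrees $\geq0$ by Lemma~\ref{lem-tor}, which proves the first claim.

After twisting $M$, it suffices to prove the following. Suppose that $H^i(I,M(\lambda))=0$ for $i\leq q$ and $|\lambda|<\epsilon$. Then every class $\alpha\in H^i(I,M\otimes_AC)$ with $i\leq q$ is zero.

The class $\alpha$ comes from one term $M\otimes_{A'}C'$ of the colimit. The ring $A'$ has finite global dimension. So $\alpha$ even comes from $M\otimes_{A'}C''$, for a subcomplex $C''\subset C'$ of finitely generated equivariant $A'$-modules. Choose $\delta>0$ with $c\delta<\epsilon$. By Theorem~\ref{th-normal}(c), we can fix $m$ so that the finitely many generators of $C''$ satisfy $|f|\leq t^\delta$. For all large $n$ we then have
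\[
A'\subset A_m^{1/p^n},\qquad C''\subset(C_{m,\leq a})^{1/p^n},\qquad a=\lceil p^n\delta/\kappa\rceil.
\]

Transport Proposition~\ref{prop-small} by the $p^n$-th root map, which divides weights by $p^n$. It shows that $\alpha$ comes from $H^i(I,M\otimes J)$, where $J$ is an $r$-small object over $A_m^{1/p^n}$ and
\[
r=p^{-n}(c\kappa a+c_m).
\]
As $n\to\infty$, this tends to $c\delta$. So we may assume $r<\epsilon$.

Every representation of $H_m$ is an iterated extension of characters. Hence $M\otimes J$ is an iterated extension of objects $M(\lambda)[-j]$ with $|\lambda|<\epsilon$ and $j\geq0$, and of complexes in degrees $>q$. None of these has $I$-cohomology in degrees $\leq q$. So $\alpha=0$.
\end{proof}

\subsection{From the variety to the stack}

\begin{proof}[Proof of Theorem~\ref{th-main}]
By \eqref{eq-proj}, $\Sigma^q(\zeta^*M)=\Sigma^q(M\otimes C)$. We prove (a) and (b) for all $M$ by induction on $q$. Statement (a) is trivial for $q=-1$.

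Let $Q$ be the cone of $A\to C$. By Lemma~\ref{lem-tor}, $M\otimes Q$ lies in degrees $\geq0$. The cup product splits the map $A\otimes C\to C\otimes C$. So $Q\otimes C$ is a direct summand of $C\otimes C$. The induction hypothesis and Proposition~\ref{prop-key} give
\[
\Sigma^{q-1}(M\otimes Q)=\Sigma^{q-1}(M\otimes Q\otimes C)\subset\Sigma^{q-1}(M\otimes C\otimes C)\subset\Sigma^{q-1}(M\otimes C).
\]
The last set equals $\Sigma^{q-1}(M)$. For $\lambda\in\Lambda$ outside it, the long exact sequence shows that
\[
H^i(I,M(\lambda))\longrightarrow H^i\bigl(I,(M\otimes C)(\lambda)\bigr)
\]
is injective for $i\leq q$. This proves (b), and also the inclusion $\Sigma^q(M)\subset\Sigma^q(M\otimes C)$. The opposite inclusion is Proposition~\ref{prop-key}.
\end{proof}

\section{Consequences and a counter-example}\label{sec-conseq}

\subsection{Degree zero}

\begin{proof}[Proof of Corollary~\ref{corC}(a)]
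A section of $\Lscr(\lambda)$ on $\Ycal$ is an $I$-eigenfunction $f$ on $K$. We first show that $f$ comes from $K_1^\pf$. The open $E_1$-orbit in $K_1=G_k$ has finite stabilizers, since $\dim E_1=\dim G$. By Wortmann's description of the $\mu$-ordinary locus \cite{Wo}, its preimage in $K(k)$ is a single $K_\mu(k)$-orbit. The function $f$ is invariant under the kernel of $K_\mu\to E_1$. So it takes finitely many values on each fiber of $K\to K_1$ over the open orbit. These fibers are irreducible, so $f$ is constant on them. By density, $f$ descends to $K_1^\pf$.

The ring of sections of all the $\Lscr(\lambda)$ on the stack of zip flags is obtained from $k[G]$ in two steps. One takes invariants under the unipotent radical of a parabolic subgroup of $G\times G$, and then under a maximal unipotent subgroup of $L$. For an algebra with an action of a reductive group, taking invariants under the unipotent radical of a parabolic preserves finite generation \cite{Gr}. So this ring is finitely generated. Hence $C_{\rm zip}$ is the set of lattice points of a closed rational polyhedral cone, and that cone contains $\Sigma^0$.

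If $\lambda\in C_X$, a positive multiple of $\lambda$ lies in $\Sigma^0(Y)=\Sigma^0$. So $\lambda\in C_{\rm zip}$. The opposite inclusion follows from Theorem~\ref{th-main}(b) with $q=0$.
\end{proof}

\subsection{The compact case}
Suppose that $\pi=\mathrm{id}$. Then some $\Lscr(\eta)$ is ample on $Y$, and we can remove the perfection.

\begin{lemma}\label{lem-finite}
Let $\Omega$ be a compact set disjoint from $\Sigma^q$, and let $\mathscr E$ be a vector bundle on $Y$. For all large $n$, one has $H^i(Y,\mathscr E\otimes\Lscr(\lambda))=0$ for $i\leq q$ and $\lambda\in p^n\Omega\cap X^*(T)$.
\end{lemma}

\begin{proof}
We argue by induction on $i$, for all $\Omega$ and $\mathscr E$. Let $\varphi$ be the Frobenius of $Y$. Apply the case $i-1$ to the bundle $\varphi_*\Ocal_Y/\Ocal_Y$. It shows that $H^i(Y,\Lscr(\lambda))\to H^i(Y,\Lscr(p\lambda))$ is injective for $\lambda\in p^n\Omega$ and all large $n$. So $H^i(Y,\Lscr(\lambda))$ embeds in $H^i(Y^\pf,\Lscr(\lambda))$. This group vanishes by Theorem~\ref{th-main}, since $\Sigma^q$ is stable under multiplication by $p^{\pm1}$.

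For general $\mathscr E$, embed $\mathscr E$ as a subbundle of a sum of copies of a power of $\Lscr(\eta)$. Apply the case just proved to a slightly larger $\Omega$, and the case $i-1$ to the quotient bundle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}(b)--(d)]
Part (b) is contained in Lemma~\ref{lem-finite}.

Arbitrarily close to any point of $\Sigma^q\setminus\Sigma^{q-1}$, there are weights $\lambda\notin\Sigma^{q-1}$ with $H^q(\Ycal,\Lscr(\lambda))\neq0$. By Theorem~\ref{th-main}(b), this group injects into $H^q(Y^\pf,\Lscr(\lambda))$ at every level. Its image is Hecke-invariant because $\zeta$ is. This proves (c).

If $\Lscr(\lambda)$ is ample, so are the bundles of nearby weights. Serre duality and Serre vanishing then give $-\lambda\notin\Sigma^{\dim Y-1}$. Conversely, suppose $-\lambda\notin\Sigma^{\dim Y-1}$, and take $\Lscr(\eta)$ very ample. By Lemma~\ref{lem-finite} and Serre duality, $\Lscr(p^n\lambda-\eta)$ is $0$-regular for large $n$. It is therefore globally generated, and $\Lscr(\lambda)$ is ample.
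\end{proof}

\subsection{The counter-example}
Let $X$ be the compact PEL threefold attached to a totally indefinite quaternion division algebra over a totally real cubic field. Suppose that $p$ is inert in the field and that the algebra is split at $p$. Here $P=B$ and $Y=X$.

\begin{proposition}\label{prop-counter}
There is a weight $\lambda$ such that $\Lscr(-\lambda)$ is ample on $X$ and $H^2(\GZip^\pf,\Lscr(\lambda))\neq0$. Hence Theorem~\ref{thB} fails for $q=2$ if $\Ycal$ is replaced by the stack of zip flags.
\end{proposition}

\begin{proof}
The group $G_k\subset GL_2^3$ consists of the triples with equal determinants. We record weights by their restriction to the torus of $SL_2^3$, which only forgets a torsion line bundle. Let $e_j$, for $j\in\mathbf Z/3$, be the weights of the three Hodge line bundles. Their sum is ample.

The unipotent radical of $E_1$ is $(U^+\times U^-)^3$. The upper unipotent group $U^+$ acts on the left, and the lower one $U^-$ acts on the right. The cohomology of this radical on $k[G]$ is $\bigoplus_\lambda H^*(\GZip,\Lscr(\lambda))$.

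Let $(b_j,h_j)$ be the second column of the $j$-th matrix. It identifies $SL_2/U^-$ with $\mathbf A^2\setminus0$, and $U^+$ acts by $b_j\mapsto b_j+xh_j$. With a suitable numbering, $h_j$ has weight $pe_{j+1}-e_j$ and $b_j$ has weight $pe_{j+1}+e_j$. We use one class from each factor.
\begin{enumerate}[(1)]
\item The invariant function $h_1^a$, in degree $0$.
\item The coboundary, in degree $1$, of the invariant function $b_2^{-n}$ on the divisor $h_2=0$. Its restriction to $U^-$ is the nonzero class $b_2^{-n}h_2^{-1}$ in $H^1(\mathbf A^2\setminus0,\Ocal)$.
\item The homomorphism $x\mapsto x^{p^r}$ on $U^+$, in degree $1$ and weight $2p^re_3$. It is nonzero because inflation is injective on $H^1$ and $k$ is a direct summand of $k[b_3,h_3]$.
\end{enumerate}
For the same reasons, no power of Frobenius kills these classes. By the K\"unneth formula on $SL_2^3$, the same is true of their product. Its weight is
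\[
-a\,e_1+(pa-n+1)\,e_2+(2p^r-pn-p)\,e_3.
\]
Choose $r>1$ with $p^{r-1}\equiv1\pmod{p^2+p-1}$. Put $a=2(p^r-p)/(p^2+p-1)$ and $n=(p+1)a+1$. The weight is then $-a(e_1+e_2+e_3)$.
\end{proof}

\subsection{Concluding remarks}
Theorem~\ref{th-main} compares the first degree in which cohomology appears near a given weight. It reduces the determination of that degree to the rational cohomology of $I$ acting on $\Ocal(K)$. We have not computed the sets $\Sigma^q$ explicitly.

Two cases are not covered. For non-compact Hodge-type varieties beyond those of Theorem~\ref{thB}, we have not verified Hypothesis~\ref{hyp}. Also, the conjecture of \cite{GK} is stated for more general schemes over the stack of $G$-zips, whereas our proof needs the $G$-zip to lift to a shtuka.

\end{document}
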